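\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mh}{\widehat{M}}

\begin{document}

\title[Minimal submanifolds of almost round spheres]{Closed minimal submanifolds of arbitrary topology in almost round spheres}
\author{Claude}
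\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every codimension, which closed manifolds of dimension $n\ge 3$ occur as minimal submanifolds of almost round spheres. We prove the following theorems. A.~Every closed $n$-manifold that immerses in $\Sph^N$, $N>n$, immerses minimally for metrics which are arbitrarily $C^\infty$-close to the round metric and equal to it outside an arbitrarily small ball. For $N\ge 2n+1$ the immersion can be taken to be an embedding. B.~A single such metric on $\Sph^{2n+2}$ contains every closed $n$-manifold as an embedded minimal submanifold.

The mean curvature of a given immersion is balanced by the fluxes of many small catenoidal necks. Each neck is then closed off by a great sphere, which leaves the topology unchanged.
\end{abstract}

\maketitle

\section{Introduction}

Let $g_0$ be the round metric on the unit sphere $\Sph^N$. A basic question about the closed minimal submanifolds of $\Sph^N$ is what topology they can have. For surfaces, Lawson \cite{lawson} immersed every closed surface other than $\mathbb{RP}^2$ minimally in $\Sph^3$ and embedded the orientable ones. Embedded nonorientable examples in $\Sph^4$ were recently constructed in \cite{kkms}.

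Much less is known in dimensions three and higher. Examples come from equivariant geometry \cite{hsiang:lawson,hhs,carlotto:schulz,wang}, from twisted and spiral products \cite{haskins:kapouleas,li:zhang}, from links of complex cones and from gluing. These methods produce manifolds of special form. In the other direction, the classical restrictions, such as Frankel's theorem on hypersurfaces \cite{frankel}, rest on positivity of the ambient curvature, and so hold for all metrics near $g_0$. This leads to the following problem.

\medskip
\noindent\emph{Which closed manifolds are minimal submanifolds of $\Sph^N$ for metrics arbitrarily close to $g_0$?}
\medskip

Minimal submanifolds of a fixed simple type have been studied in this setting. White \cite{white:space} found almost round metrics on $\Sph^3$ with exactly four minimal two-spheres. Minimal hyperspheres in almost round four-spheres are studied by Carlotto \cite{carlotto} and by Carlotto--Li--Wang \cite{clw}. We know of no earlier existence result for a general manifold of dimension at least three.

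\subsubsection*{The main results}
We solve the problem for all $n\ge3$ and in every codimension. All manifolds are connected. A closed minimal immersion is \emph{nondegenerate} if it has no nonzero Jacobi field.

\begin{mtheorem}\label{T:A}
Let $3\le n<N$ and let $M$ be a closed $n$-manifold that admits an immersion in $\Sph^N$. Let $U\subset \Sph^N$ be a nonempty open set. Then every neighbourhood of $0$ in $C^\infty(\Sph^N)$ contains a function $\varphi$, supported in $U$, such that $M$ has a nondegenerate minimal immersion in $(\Sph^N,e^{2\varphi}g_0)$. If $N\ge 2n+1$, the immersion can be chosen to be an embedding.
\end{mtheorem}

The hypothesis is clearly necessary, and by Whitney's theorem it is automatic when $N\ge 2n+1$. By nondegeneracy, the minimal immersion persists for an open set of metrics whose closure contains $g_0$.

Any embedded submanifold becomes minimal after some conformal change, but the gradient of the conformal factor must then be as large as the mean curvature. The point of Theorem \ref{T:A} is that all derivatives of $\varphi$ can be made small while $N$ stays fixed. Thus no condition on the ambient metric that is $C^\infty$-open and satisfied by $g_0$, curvature pinching for instance, restricts the diffeomorphism type of a closed immersed minimal submanifold of dimension at least three.

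Control of the support of $\varphi$ lets us treat all manifolds at once.

\begin{mtheorem}\label{T:B}
Let $n\ge 3$ and let $U\subset\Sph^{2n+2}$ be a nonempty open set. Every neighbourhood of $0$ in $C^\infty(\Sph^{2n+2})$ contains a function $\varphi$, supported in $U$, such that every closed $n$-manifold has a minimal embedding in $(\Sph^{2n+2},e^{2\varphi}g_0)$.
\end{mtheorem}

Stably parallelisable $n$-manifolds immerse in $\R^{n+1}$ \cite{hirsch}. They include all orientable $3$-manifolds and all homotopy spheres \cite{kervaire:milnor}. Every finitely presented group is the fundamental group of a closed hypersurface in $\R^5$. So Theorem \ref{T:A} has the following consequence in codimension one.

\begin{mcorollary}
For suitable metrics arbitrarily $C^\infty$-close to the round one:
\begin{itemize}
\item[(i)] any given closed orientable $3$-manifold immerses minimally in $\Sph^4$;
\item[(ii)] any given homotopy $n$-sphere, $n\ge3$, immerses minimally in $\Sph^{n+1}$;
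\item[(iii)] any given finitely presented group is the fundamental group of a closed immersed minimal hypersurface of $\Sph^5$.
\end{itemize}
\end{mcorollary}

We do not settle the corresponding question for the metric $g_0$ itself. Remark \ref{R:round} explains why our construction needs $\varphi\ne0$.

\subsubsection*{Balancing the mean curvature}
We start from any immersion of $M$ in $\R^N$ and attach a small catenoid at each point of a fine net. The flux of a catenoid acts on $M$ as a point force, and we choose these forces to cancel the mean curvature. None of them may be too small, since the necks must have comparable sizes. We arrange this by the maximisation argument from Bang's solution of the plank problem \cite{bang}. The outer ends of the catenoids are left free. The result is a complete minimal immersion, with planar ends, of $M$ minus finitely many points.

\subsubsection*{Closing up the ends}
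Next we shrink this submanifold, place it at a point of $\Sph^N$ and continue each end as a great $n$-sphere. This restores the manifold $M$. Each sphere feels a small force through its neck, which we cancel by a conformal change near one point of that sphere. For this change to be $C^\infty$-small the limiting spheres must be distinct, so we have to show that no two of the planar ends need be parallel. In codimension one the tilts of the ends are too small for the gluing estimates to detect. We compute them from the flux instead.

\subsubsection*{Relation with work of other authors}
Attaching small catenoidal necks is a well-established technique \cite{mazzeo:pacard,kapouleas}. In particular, Kapouleas \cite{kapouleas} builds initial surfaces with many necks from singular solutions of the linearised equation. Complete minimal submanifolds of higher dimension with planar ends were obtained by gluing planes in \cite{fakhi:pacard,arezzo:pacard}, and our linear theory on the catenoid is that of Fakhi--Pacard \cite{fakhi:pacard}. Homological invariance of flux is used as in \cite{kks}. Haskins--Kapouleas \cite[\S 9]{haskins:kapouleas} linearise a conserved flux to find the derivative of an angular period, and we apply the same device to the direction of an end. The final perturbation to an embedding is a localised form of White's transversality argument \cite{white:transverse}.

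\subsection*{Organisation of the paper}
Section \ref{S:prelim} collects facts about graphs, planar ends and the catenoid. Section \ref{S:balance} chooses the forces. Section \ref{S:euclid} constructs the complete minimal submanifold of $\R^N$, and Section \ref{S:close} closes it up in the sphere. Theorems \ref{T:A} and \ref{T:B} are proved in Section \ref{S:proofs}.

\subsection*{Notation and conventions}
Throughout, $n\ge 3$ and $m=N-n\ge1$. The mean curvature vector $H$ is the trace of the second fundamental form. We fix $\alpha\in(0,1)$ and a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. On $\R^n\setminus\{0\}$ we put
\[
G(y)=\frac{|y|^{2-n}}{(n-2)|\Sph^{n-1}|},\qquad \beta=\Delta\big(\chi(|y|)\,G\big).
\]
Thus $\beta$ is supported in $\{1\le |y|\le 2\}$ and $\int\beta=1$.

Each submanifold will carry a positive scale function $\rho$. We write $|v|_k(x)$ for the $C^{k,\alpha}$ norm of $v$ on the ball of radius $\frac1{10}$ about $x$, taken in the induced metric multiplied by $\rho(x)^{-2}$. The constants $c,C>0$ do not depend on the small parameter in use.

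\section{Graphs, planar ends and the catenoid}\label{S:prelim}

\subsection*{The mean curvature of a deformation}
Let $Y$ be an immersion in $\R^N$ and let $V$ be a bundle of $m$-planes along $Y$ transverse to it. For a small section $v$ of $V$, let $\cH(v)$ be the mean curvature vector of $Y+v$, projected to $V$ along the tangent space of $Y+v$. Write
\[
\cH(v)=\cH(0)+Lv+Q(v),
\]
where $L$ is the linearisation at $0$. If $Y$ is minimal, then $v\mapsto v^\perp$ conjugates $L$ to the Jacobi operator.

In all our applications $Y$ and $V$ have uniformly bounded geometry at the scale $\rho$, and $V$ is uniformly transverse. Since $\cH(v)$ is a smooth function of the $2$-jet of $v$, Taylor's theorem and scaling give
\begin{equation}\label{E:Q}
|Q(v)-Q(v')|_0\le C\rho^{-3}\big(|v|_2+|v'|_2\big)|v-v'|_2\qquad\text{if } |v|_2,|v'|_2\le c\rho .
\end{equation}
If $Y$ is the graph of an $\R^m$-valued function $u$ on a domain in $\R^n$ and $V=\R^m$, then $\cH(v)=\cM(u+v)$, where
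\begin{equation}\label{E:graph}
\cM(u)=g^{ab}\partial_a\partial_bu,\qquad g_{ab}=\delta_{ab}+\langle\partial_au,\partial_bu\rangle .
\end{equation}

\subsection*{Planar ends and flux}

\begin{definition}\label{D:planar}
Let $M$ be closed and $\Sigma=M\setminus\{q_1,\dots,q_k\}$. An immersion $Y:\Sigma\to\R^N$ has \emph{planar ends} if near each $q_j$ there is a coordinate $y$, with $y/|y|^2$ a chart centred at $q_j$, in which
\[
Y(y)=A_j(y)+u_j(y),\qquad |\nabla^lu_j|\le C_l|y|^{-1/2-l}\quad(l\ge0),
\]
for an injective affine map $A_j:\R^n\to\R^N$. The \emph{direction} $T_j$ of the end is the linear subspace parallel to $A_j(\R^n)$.
\end{definition}

On such a $\Sigma$ we let $\rho$ be smooth, positive and equal to $|y|$ on the ends. The \emph{flux} of a minimal submanifold of $\R^N$ through a closed cooriented hypersurface is the integral of the unit conormal. The coordinate functions are harmonic, so hypersurfaces that bound a compact region together have the same flux.

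\begin{lemma}\label{L:flux}
The flux through a cross-section of a planar end of a minimal immersion is orthogonal to the direction of the end.
\end{lemma}

\begin{proof}
Write the end as the graph of a function $u$ over its asymptotic plane. If $|u|_2=O(\rho^{-a})$ with $a>0$, then $\Delta u=O(\rho^{-3a-4})$ by \eqref{E:graph}. Hence $|u|_2=O(\rho^{-\min(a+1,n-2)})$. Starting from $a=\frac12$, we reach $|u|_2=O(\rho^{2-n})$ in finitely many steps. The component of the flux through $\{\rho=R\}$ parallel to the plane is at most $C\int_{\rho=R}|\nabla u|^2=O(R^{1-n})$. It does not depend on $R$, so it vanishes.
\end{proof}

We use the following form of the Fredholm theory of \cite{lockhart:mcowen,mazzeo}. Let $Y$ be minimal with planar ends, and assign a number $\mu\notin\mathbb{Z}$ to each end. Then the Jacobi operator
\begin{equation}\label{E:LM}
\{v:|v|_2=O(\rho^{\mu})\}\longrightarrow\{f:|f|_0=O(\rho^{\mu-2})\}
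\end{equation}
is Fredholm. It is onto if and only if there is no nonzero Jacobi field that is $O(\rho^{2-n-\mu})$ on every end.

\subsection*{The catenoid}
Let $r(s)=\cosh((n-1)s)^{1/(n-1)}$ and $h(s)=\int_{-\infty}^sr^{2-n}$. Write a nonzero vector $F\in\R^m$ as $F=|\Sph^{n-1}|\tau^{n-1}\nu$, with $\tau>0$ and $|\nu|=1$. The catenoid
\[
K_F=\{(\tau r(s)\theta,\ \tau h(s)\nu): s\in\R,\ \theta\in\Sph^{n-1}\}\subset\R^n\times\R^m
\]
is minimal. We denote the $\R^n$ coordinate by $y$ and set $\rho=|y|$. The \emph{lower half} $\{s\le0\}$ is the graph of a function $c_F$ with
\begin{equation}\label{E:cF}
|c_F-FG|_2\le C\tau^{3n-3}\rho^{4-3n}\qquad(\rho\ge2\tau).
\end{equation}
The \emph{upper half} $\{s\ge0\}$ is the graph of $\tau h(\infty)\nu-c_F$.

On one catenoid with $\tau=1$ fix a transverse bundle $V$ which equals $\R^m$ where $\rho\ge2$. Carry it to every $K_F$ by a dilation and a rotation of $\R^m$. On the upper half we consider sections of the form $v=(1-\chi(\rho/2\tau))(b+By)+v'$, where $b\in\R^m$ and $B:\R^n\to\R^m$ is linear, with the norm
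\[
\|v\|_+=\tau^{-1}|b|+|B|+\sup\,\tau^{-3/2}\rho^{1/2}|v'|_2 .
\]
We call $B$ the \emph{tilt} of $v$.

\begin{lemma}\label{L:cat}
On $K_F$ the following hold, with $C$ independent of $F$.
\begin{itemize}
\item[(i)] Suppose that $|f|_0\le\tau^{-1}(\tau/\rho)^{n+1/2}$ on the lower half and $|f|_0\le\tau^{-1}(\tau/\rho)^{5/2}$ on the upper half. Then $Lv=f$ has a solution, linear in $f$, with $\|v\|_+\le C$ and with $|v|_2\le C\tau(\tau/\rho)^{n-3/2}$ on the lower half.
\item[(ii)] For $e\in\R^m$ there is a solution of $LZ_e=0$, linear in $e$, with $\|Z_e\|_+\le C|e|\tau^{1-n}$ and with $|Z_e-eG|_2\le C|e|\tau^{2n-2}\rho^{4-3n}$ on the lower half.
\item[(iii)] If $m\ge2$, there is a solution of $LW=0$ whose tilt has norm $1$, with $\|W\|_+\le C$ and with $|W|_2\le C\tau^n\rho^{1-n}$ on the lower half.
\end{itemize}
\end{lemma}

\begin{proof}
By scaling we may take $\tau=1$. The Jacobi operator is the direct sum of $\Delta+|A|^2$ and of $m-1$ copies of $\Delta$, where $A$ is the second fundamental form.

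(i) Apply \eqref{E:LM} with $\mu=\frac32-n$ on the lower end and $\mu=\frac32$ on the upper end. Consider a solution of one of the two scalar equations which is $O(\rho^{1/2})$ on the lower end and $O(\rho^{1/2-n})$ on the upper end. Expand it in spherical harmonics. On either end, a nonzero mode of degree $l$ behaves like $\rho^l$ or like $\rho^{2-n-l}$. The decay on the upper end therefore excludes $l=0$ and $l=1$, and a mode with $l\ge2$ is $O(\rho^{-n})$ on both ends.

Horizontal translations show that $r^{1-n}$ solves the degree one equation for $\Delta+|A|^2$. So for $l\ge2$ it is a positive strict supersolution of the degree $l$ equation, for both operators. The quotient of the mode by $r^{1-n}$ tends to zero at both ends, and hence vanishes by the maximum principle. Thus \eqref{E:LM} is onto and has a bounded right inverse.

Let $v$ be the resulting solution. On the upper end \eqref{E:graph} gives $\Delta_{\R^n}v=f+O(\rho^{-2n}|v|_2)=O(\rho^{-5/2})$. This equation has a solution which is $O(\rho^{-1/2})$. It differs from $v$ by a harmonic function of growth $O(\rho^{3/2})$, and such a function is affine up to $O(\rho^{2-n})$. Hence $\|v\|_+\le C$.

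(ii) Differentiate the family $K_F$ with respect to $F$ in the direction $e$.

(iii) Take a nonzero harmonic function $a(s)\theta_1$ on $K_F$ which is $O(\rho^{1-n})$ on the lower end, and multiply it by a unit vector of $\R^m$ orthogonal to $\nu$. As in (i), on the upper end it is affine up to $O(\rho^{-1/2})$. It is odd in $\theta$, so $b=0$. By the maximum principle $B\ne0$, and we normalise.
\end{proof}

\section{Balancing the mean curvature by point forces}\label{S:balance}

Fix an immersion $X$ of a closed $n$-manifold $M$ in $\R^N$. For small $\delta>0$ consider the dilated immersion $\delta^{-1}X$. Choose a maximal set of points $p_1,\dots,p_k$ whose mutual distances in its induced metric are at least $20$. Every point of $M$ is within $20$ of some $p_j$, and every $p_j$ is within $50$ of another one.

Near $p_j$ the immersion is the graph of a function of size $O(\delta)$, in every $C^l$ norm, over its tangent plane. Let $y$ be the coordinate on this plane, and multiply the graph function by $1-\chi(|y|/4)$. Doing this for all $j$ gives an immersed manifold $\Mh$ which is flat on each disc $\{|y|\le4\}$. The second fundamental form of $\Mh$ and its derivatives are $O(\delta)$. In particular, on balls of any fixed radius $\Mh$ is $O(\delta)$-close to a plane.

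Let $\beta_j$ be the function $\beta(y)$ on the $j$th disc, extended by zero, and let $N_j\cong\R^m$ be the normal space of that disc. In this section $\nabla$ and $\Delta$ are the connection and Laplacian of the normal bundle of $\Mh$.

\begin{lemma}\label{L:base}
Let $f$ be a bounded normal field on $\Mh$ and let $s_j\in N_j$. For small $\delta$ there is a unique solution $u$, $a_j\in N_j$ of
\[
\Delta u+\sum_ja_j\beta_j=f,\qquad \int u\,\beta_j=s_j\quad(1\le j\le k).
\]
It satisfies $\sup|u|+\max|a_j|\le C(\sup|f|+\max|s_j|)$.
\end{lemma}

\begin{proof}
Let $\zeta_j=\chi(|y|/2)$ on the $j$th disc. Subtracting $\sum s_j\zeta_j$ from $u$, we may assume that all $s_j$ vanish.

Regarded as an $\R^N$-valued function, $u$ satisfies $|du|\le|\nabla u|+C\delta|u|$. The Poincar\'e inequality on the ball $\Omega_j$ of radius $60$ about $p_j$ therefore gives
\begin{equation}\label{E:poincare}
\int_{\Omega_j}|u|^2\le C\int_{\Omega_j}|\nabla u|^2\qquad\text{whenever }\int u\,\beta_j=0 .
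\end{equation}
The balls $\Omega_j$ cover $\Mh$ with bounded overlap. So $\int\frac12|\nabla u|^2+\langle f,u\rangle$ is coercive and strictly convex on the space of sections satisfying the constraints. Its minimiser and the Lagrange multipliers give the unique solution.

For the estimate fix $x\in\Mh$. Let $d$ be the distance from $x$, where the parts of a path inside the discs $\{|y|\le2\}$ are given length zero. Then $d$ is $1$-Lipschitz and constant on each of these discs, and $d\ge\frac12\operatorname{dist}(x,\cdot)-C$. Put $\omega=e^{-\kappa d}$ with $0<\kappa<1$. The section $\omega^2u$ satisfies the constraints. Testing the equation against it gives
\[
\int\omega^2|\nabla u|^2\le\int\omega^2|f||u|+2\kappa\int\omega^2|u||\nabla u| .
\]
By \eqref{E:poincare} we also have $\int\omega^2|u|^2\le C\int\omega^2|\nabla u|^2$, with $C$ independent of $\kappa$. For a small fixed $\kappa$ it follows that $\int\omega^2|u|^2\le C\int\omega^2|f|^2$.

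Balls of radius $R$ in $\Mh$ have volume at most $CR^n$, so $\int\omega^2\le C$. Hence the $L^2$ norm of $u$ on every unit ball is at most $C\sup|f|$. Testing against $\zeta_j$ now bounds $a_j$, and interior estimates bound $\sup|u|$.
\end{proof}

\begin{prop}[Choice of the forces]\label{P:forces}
Let $H$ be the mean curvature vector of $\Mh$. There are a normal field $u_0$ and vectors $F_j\in N_j$ such that
\begin{equation}\label{E:balance}
H+\Delta u_0+\sum_jF_j\beta_j=0,\qquad \|u_0\|_{C^{2,\alpha}}\le C\delta,\qquad c\delta\le|F_j|\le C\delta .
\end{equation}
\end{prop}

\begin{proof}
For $s=(s_j)$ put
\[
E(s)=\min\Big\{\int\tfrac12|\nabla u|^2-\langle H,u\rangle\ :\ \int u\,\beta_j=s_j\text{ for all }j\Big\}.
\]
The minimiser solves the equation in \eqref{E:balance} with $F_j=\partial E/\partial s_j$. The function $E$ is a quadratic polynomial. Its quadratic part $q$ is given by the same formula with $H=0$. If $\sigma=(\sigma_i)$ has only one nonzero entry $\sigma_j$, then \eqref{E:poincare}, applied at a neighbour of $p_j$, shows that $q(\sigma)\ge c|\sigma_j|^2$.

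Choose $s$ to maximise $E$ subject to $|s_j|=\delta$ for all $j$, and let $u_0$ be the corresponding minimiser. Replacing $s_j$ by $-s_j$ cannot increase $E$, so
\[
0\ge-2\langle F_j,s_j\rangle+4c\delta^2 .
\]
This is the lower bound for $|F_j|$. The upper bounds follow from Lemma \ref{L:base} and Schauder estimates, since $H=O(\delta)$ in $C^1$.
\end{proof}

\section{Complete minimal submanifolds with non-parallel planar ends}\label{S:euclid}

In this section we prove the following result.

\begin{prop}\label{P:euclid}
Suppose that the closed $n$-manifold $M$ immerses in $\R^N$. Then for some $k\ge2$ there is a minimal immersion $Y$ of $\Sigma=M\setminus\{q_1,\dots,q_k\}$ in $\R^N$ with planar ends, such that:
\begin{itemize}
\item[(i)] the directions $T_1,\dots,T_k$ are pairwise distinct;
\item[(ii)] the Jacobi operator \eqref{E:LM}, with $\mu=\frac32$ on every end, is onto.
\end{itemize}
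\end{prop}

\subsection*{The initial submanifold}
We keep the notation of Section \ref{S:balance} and put $\tau=\delta^{1/(n-1)}$. Let $K_j$ be the catenoid $K_{F_j}$, placed so that its lower end is asymptotic to the plane of the $j$th flat disc. By \eqref{E:balance} its waist radius $\tau_j$ lies between $c\tau$ and $C\tau$.

For each $j$ remove the disc $\{|y|<2\}$ from $\Mh$. Put in its place the upper half of $K_j$, the part $\{\rho\le1\}$ of the lower half, and the graph of $\chi(|y|)c_{F_j}$ over $\{1\le|y|\le2\}$. This defines an immersion $Y_0$ of a manifold $\Sigma$. Using radial diffeomorphisms we identify $\Sigma$ with $M\setminus\{p_1,\dots,p_k\}$.

On the catenoids we take $V$ and $\rho$ as in Section \ref{S:prelim}. Elsewhere $V$ is the normal bundle of $\Mh$ and $\rho=1$. From now on $\cH$, $L$ and $Q$ refer to $Y_0$. By \eqref{E:graph} and \eqref{E:cF},
\begin{equation}\label{E:H0}
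\cH(0)=H+\sum_jF_j\beta_j+O(\delta^3),
\end{equation}
where the error is supported on the annuli $\{1\le|y|\le2\}$.

Let $\Sigma^+$ be the union of the upper halves and let $\Sigma^-$ be the rest of $\Sigma$. Define
\[
w=\begin{cases}\delta+\delta\tau^{1/2}\rho^{-n-1/2}&\text{on }\Sigma^-,\\ \tau^{3/2}\rho^{-5/2}&\text{on }\Sigma^+.\end{cases}
\]
Both expressions are comparable to $\tau^{-1}$ at the waists. We use Banach spaces $\cX$ and $\cY$ of sections of $V$, with norms
\[
\|v\|_{\cX}=\sup_{\Sigma^-}\frac{|v|_2}{\delta\rho^{2-n}}+\max_j\|v|_{K_j}\|_+,\qquad \|f\|_{\cY}=\sup_\Sigma\frac{|f|_0}{w}.
\]
On $\Sigma^-$ we have $c\tau\le\rho\le1$. Since $\delta/\tau=\tau^{n-2}\le\tau$, this gives
\begin{equation}\label{E:small}
\delta^2\rho^{-n-1}\le C\tau w\qquad\text{on }\Sigma^- .
\end{equation}

We transfer sections to $\Sigma$ in two ways. For a normal field $u$ on $\Mh$, let $\overline u$ be $(1-\chi(\rho/2\tau_j))u$ on the lower halves, zero on $\Sigma^+$, and $u$ elsewhere. For a section $v$ on $K_j$, let $\widetilde v$ be $v$ on the upper half, $\chi(|y|)v$ on the lower half and the adjoining annulus, and zero elsewhere. We write $Z_{j,e}$ for the field $Z_e$ on $K_j$.

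\begin{lemma}\label{L:transfer}
Suppose that $|u|_2\le\delta$, for the scale function equal to $\max(|y|,\tau_j)$ on the discs $\{|y|\le1\}$ and to $1$ elsewhere. Suppose also that $|e|\le\delta$. Then $\|\overline u\|_{\cX}+\|\widetilde Z_{j,e}\|_{\cX}\le C$ and
\[
\|L\overline u-\overline{\Delta u}\|_{\cY}+\|L\widetilde Z_{j,e}-e\beta_j\|_{\cY}\le C\tau .
\]
\end{lemma}

\begin{proof}
The bounds in $\cX$ follow from the definitions and Lemma \ref{L:cat}(ii).

Away from the flat discs the coefficients of $L-\Delta$ are $O(\delta)$. Over the flat discs, on the support of $\overline u$, the immersion $Y_0$ is a graph of slope $O(\delta\rho^{1-n})$, and we use \eqref{E:graph}. In both regions $|(L-\Delta)\overline u|_0\le C\delta^2\rho^{-n-1}$. The derivatives of the cut-off contribute $O(\delta\tau^{-2})$ where $\rho$ is comparable to $\tau$, and this obeys the same bound. Now apply \eqref{E:small}.

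Finally, $L\widetilde Z_{j,e}$ vanishes off the annulus $\{1\le|y|\le2\}$, and on it equals $e\beta_j+O(\delta^3)$.
\end{proof}

\subsection*{The linear equation}

\begin{lemma}\label{L:inverse}
For small $\delta$, the operator $L:\cX\to\cY$ has a right inverse $P$ with $\|P\|\le C$.
\end{lemma}

\begin{proof}
Let $\|f\|_{\cY}\le1$. The two terms of $w$ on $\Sigma^-$ agree at $\rho_*=\tau^{1/(2n+1)}$, and $\tau\ll\rho_*\ll1$. Let $f_j$ be the section on $K_j$ equal to $f$ on the upper half and to $\chi(\rho/\rho_*)f$ on the lower half. Up to a constant factor it satisfies the hypothesis of Lemma \ref{L:cat}(i). Let $v_j$ be the solution given there. On the lower half
\[
|v_j|_2\le C\delta\tau^{1/2}\rho^{3/2-n}.
\]
Hence $\|\widetilde v_j\|_{\cX}\le C$. The difference $L\widetilde v_j-f_j$ is supported on $\{1\le|y|\le2\}$ and is $O(\delta\tau^{1/2})$.

The remainder $f'=f-\sum f_j$ is supported in $\Sigma^-\cap\{\rho\ge\rho_*\}$ and satisfies $|f'|_0\le C\delta$. Regard it as a normal field on $\Mh$, and solve $\Delta u+\sum a_j\beta_j=f'$ by Lemma \ref{L:base} with all $s_j=0$. Then $\sup|u|+\max|a_j|\le C\delta$. Schauder estimates at the scale $\rho$ give $|u|_2\le C\delta$.

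Put $P_0f=\overline u+\sum_j(\widetilde v_j+\widetilde Z_{j,a_j})$. Terms with different $j$ have disjoint supports. By Lemma \ref{L:transfer}, $\|P_0f\|_{\cX}\le C$ and $\|LP_0f-f\|_{\cY}\le C\tau^{1/2}$. We take $P=P_0(LP_0)^{-1}$.
\end{proof}

\subsection*{The nonlinear equation}
Let $v_0=\overline{u_0}$. By \eqref{E:balance}, $\Delta u_0$ vanishes on the discs $\{|y|<1\}$. So \eqref{E:balance}, \eqref{E:H0} and Lemma \ref{L:transfer} give $\|\cH(0)+Lv_0\|_{\cY}\le C\tau$. Since $|v_0|_2\le C\delta$, estimates \eqref{E:Q} and \eqref{E:small} give $\|Q(v_0)\|_{\cY}\le C\tau$.

We claim that for $\|v\|_{\cX},\|v'\|_{\cX}\le c$,
\begin{equation}\label{E:lip}
\|Q(v_0+v)-Q(v_0+v')\|_{\cY}\le C\big(\tau+\|v\|_{\cX}+\|v'\|_{\cX}\big)\|v-v'\|_{\cX}.
\end{equation}
On $\Sigma^-$, and near the waists, this follows from \eqref{E:Q}. Indeed, the term involving $v_0$ is controlled by \eqref{E:small}, and the other terms by
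\[
\rho^{-3}(\delta\rho^{2-n})^2=\delta\tau^{1/2}\rho^{-n-1/2}(\tau/\rho)^{n-3/2}\le Cw .
\]
On the rest of $\Sigma^+$ we use \eqref{E:graph}, which is linear in the second derivatives. There $v_0=0$, $|\nabla v|_0\le C\|v\|_{\cX}$, $|\nabla^2v|_0\le Cw\|v\|_{\cX}$ and $|\nabla^2c_{F_j}|_0\le C\tau^{n-1}\rho^{-n}\le Cw$. This proves \eqref{E:lip}.

Consequently $f\mapsto-\cH(0)-Lv_0-Q(v_0+Pf)$ is a contraction of a ball of radius $C\tau$ in $\cY$. So for a suitable constant $C_0$ and all small $\delta$ the set
\[
\cS=\{v\in\cX:\|v\|_{\cX}<C_0\tau,\ \cH(v_0+v)=0\}
\]
is nonempty. For $v\in\cS$ the map $Y=Y_0+v_0+v$ is a minimal immersion. By elliptic regularity it is smooth and has planar ends. The direction $T_j$ is the graph of the tilt $B_j$ of $v$ on $K_j$.

Let $L_v$ be the derivative of $\cH$ at $v_0+v$. By \eqref{E:lip}, $\|L_v-L\|\le C\tau$, so $L_v$ has a right inverse $P_v$ with $\|P_v\|\le C$. For fixed $\delta$ the map $\cH$ is smooth from a ball in $\cX$ to $\cY$. Therefore $\cS$ is a manifold, with tangent space $\ker L_v$ at $v$. Any $W\in\cX$ yields a tangent vector $Z=W-P_vL_vW$, and
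\begin{equation}\label{E:correct}
\|Z-W\|_{\cX}\le C\big(\|LW\|_{\cY}+\tau\|W\|_{\cX}\big).
\end{equation}

\subsection*{Separating the directions of the ends}

\begin{lemma}\label{L:separate}
Let $\delta$ be small, let $v\in\cS$, and suppose that $T_i=T_j$ with $i\ne j$. Then there is a tangent vector to $\cS$ at $v$ along which $T_i$ and $T_j$ have different derivatives.
\end{lemma}

\begin{proof}
\emph{Case $m\ge2$.} Take the field $W$ of Lemma \ref{L:cat}(iii) on $K_i$. Then $\|\widetilde W\|_{\cX}\le C$ and $\|L\widetilde W\|_{\cY}\le C\tau$. By \eqref{E:correct}, along the corresponding tangent vector we have $|\dot B_i|=1+O(\tau)$ and $|\dot B_j|=O(\tau)$.

\emph{Case $m=1$.} We first express the tilt $B_l$ of any end in terms of the flux. Near the sphere $\{|y|=\frac12\}$ on the lower half of $K_l$, the immersion $Y$ is the graph of a function $\delta z$. By \eqref{E:cF} and the bound on $v$,
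\[
z=\delta^{-1}F_lG+\delta^{-1}u_0+O(\tau)\qquad\text{in }C^2 .
\]
Let $\eta=y/|y|$ and $J=(1+\delta^2|\nabla z|^2)^{1/2}$. The flux through this sphere is
\[
\Big(\int J\eta-\delta^2J^{-1}\partial_\eta z\,\nabla z,\ \ \delta\int J^{-1}\partial_\eta z\Big)\in\R^n\times\R .
\]
Its last component is nonzero, because $|F_l|\ge c\delta$. By Lemma \ref{L:flux} the flux is a multiple of $(-B_l,1)$. Since $\int\eta=0$, it follows that $B_l=\delta\Lambda_\delta(z)$, where $\Lambda_\delta$ and its derivative converge uniformly, as $\delta\to0$, to those of
\[
\Lambda_0(z)=-\Big(\int\partial_\eta z\Big)^{-1}\int\Big(\tfrac12|\nabla z|^2\eta-\partial_\eta z\,\nabla z\Big).
\]
For harmonic $z$ both integrals are independent of the radius of the sphere. Shrinking the sphere shows that
\begin{equation}\label{E:Lambda}
\Lambda_0(aG+u)=\nabla u(0)\qquad\text{if $a\ne0$ and $u$ is harmonic on the unit ball.}
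\end{equation}

Now choose $p_o\ne p_i$ within distance $50$ of $p_i$, and let $R$ be a large constant. For small $\delta$, the ball of radius $3R$ about $p_o$ is an almost flat graph over the plane of the disc at $p_o$. We use the coordinate $y$ of that plane throughout the ball, and trivialise the normal bundle there. Put
\[
u_1=\big(\chi(|y|/R)-\chi(|y|)\big)G,\qquad W=\delta\big(\overline{u_1}+\widetilde Z_{o,1}\big).
\]
Then $\Delta u_1=-\beta_o+O(R^{-n})+o(1)$, where $o(1)\to0$ as $\delta\to0$ with $R$ fixed. By Lemma \ref{L:transfer} and \eqref{E:correct}, there is a tangent vector $Z$ with $\|Z-W\|_{\cX}\le CR^{-n}+o(1)$.

Consider $\delta^{-1}W$ on the sphere used to compute $B_l$. It is $G+o(1)$ if $l=o$. If $p_l\ne p_o$ is within $R/2$ of $p_o$, it is $G(\cdot-p_o)+o(1)$, and $G(\cdot-p_o)$ is harmonic near $p_l$. For all other $l$ it is $O(R^{2-n})$. Differentiating \eqref{E:Lambda}, we find that along $Z$
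\[
\delta^{-1}\dot B_l=O(R^{-1})+o(1)+
\begin{cases}\nabla G(p_l-p_o)&\text{if }0<\operatorname{dist}(p_l,p_o)\le R/2,\\ 0&\text{otherwise.}\end{cases}
\]
The map $\nabla G$ is a homeomorphism of $\R^n\setminus\{0\}$ which exchanges $0$ and $\infty$. The distance from $p_i$ to $p_o$ lies in a fixed compact subset of $(0,\infty)$, and the points $p_l$ are uniformly separated. So $\nabla G(p_i-p_o)$ is at distance at least $c$ from $0$ and from $\nabla G(p_l-p_o)$ for every $l\ne i,o$ in the ball, with $c$ independent of $R$.

Choose $R$ large and then $\delta$ small. If $p_j$ is within $R/2$ of $p_o$, the coordinate frames at $p_i$ and $p_j$ agree up to $o(1)$, and the derivatives of $T_i$ and $T_j$ differ. Otherwise the two derivatives have different norms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:euclid}]
Fix a small $\delta$, and choose $v\in\cS$ for which the number of pairs $i\ne j$ with $T_i=T_j$ is least. Suppose there is such a pair. By Lemma \ref{L:separate} a small motion in $\cS$ separates it, while distinct directions stay distinct. This contradicts the choice of $v$, and so (i) holds.

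For (ii), let $\zeta$ be a Jacobi field with $|\zeta|_2=O(\rho^{1/2-n})$. Since $L_v$ is onto, every smooth compactly supported normal field $f$ is the image under the Jacobi operator of a field $v'$ with $|v'|_2=O(\rho)$. In Green's formula for $v'$ and $\zeta$ on $\{\rho\le R\}$ the boundary term is $O(R^{-1/2})$. Hence $\int\langle f,\zeta\rangle=0$ for all such $f$, and $\zeta=0$.
\end{proof}

\section{Closing up the ends in the round sphere}\label{S:close}

We now fix $Y:\Sigma\to\R^N$ as in Proposition \ref{P:euclid}. The small parameter in this section is $\eps$, and constants may depend on $Y$. Let $x_0=(1,0)\in\Sph^N\subset\R\times\R^N$, and let $S_j=\Sph^N\cap(\R\times T_j)$. These are distinct great $n$-spheres through $x_0$.

\begin{prop}\label{P:close}
For each $j$ let $D_j\subset S_j\setminus\{x_0\}$ be a closed disc. For small $\eps>0$ there are immersions $Y_\eps:M\to\Sph^N$ with the following properties as $\eps\to0$.
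\begin{itemize}
\item[(i)] Outside any small ball about $x_0$, the immersion $Y_\eps$ consists of one normal graph over each $S_j$, and these graphs tend to zero in $C^\infty$.
\item[(ii)] $Y_\eps$ is minimal for $g_0$ except on the parts of these graphs that lie over the discs $D_j$.
\end{itemize}
\end{prop}

The normal bundle of $S_j$ is trivial, and its Jacobi operator is $\Delta+n$ on each component.

\begin{lemma}\label{L:sphere}
There is a finite-dimensional space $\cW_j$ of smooth normal fields, supported in the interior of $D_j$, with the following property. There is a bounded linear map $f\mapsto(v,\psi)$ from $C^{0,\alpha}(S_j)$ to $C^{2,\alpha}(S_j)\times\cW_j$ such that
\[
(\Delta+n)v=f+\psi,\qquad v(x_0)=0,\qquad\nabla v(x_0)=0 .
\]
\end{lemma}

\begin{proof}
The kernel $\mathcal K$ of $\Delta+n$ consists of the fields whose components are linear functions. Let $\zeta\ge0$ be a nonzero bump function in the interior of $D_j$, and put $\cW_j=\zeta\mathcal K$. There is a unique $\psi\in\cW_j$ for which $f+\psi$ is orthogonal to $\mathcal K$. The equation can then be solved. Adding a unique element of $\mathcal K$ removes the $1$-jet of the solution at $x_0$.
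\end{proof}

\begin{proof}[Proof of Proposition \ref{P:close}]
\emph{The initial submanifold.} We work in the sphere of radius $\eps^{-1}$. The central projection
\[
\Gamma_\eps(x)=\frac{(\eps^{-1},x)}{\sqrt{1+\eps^2|x|^2}}
\]
maps $\R^N$ onto a hemisphere and maps affine planes into great spheres. It pulls the round metric back to a metric $g_\eps$ which differs from the Euclidean one by $O(\eps^2|x|^2)$.

On the $j$th end replace $Y=A_j+u_j$ by $A_j+\chi(\eps|y|)u_j$, and apply $\Gamma_\eps$. For $|y|\ge2/\eps$ the image lies in a great $n$-sphere, and we complete it by the rest of that sphere. The added disc is attached by a projectively linear map, so the resulting closed immersed manifold $M_\eps$ is diffeomorphic to $M$. On $M_\eps$ we replace $\rho$ by $\min(\rho,2/\eps)$, extended as a constant.

For a normal field $v$ on $M_\eps$, project $M_\eps+v$ radially to the sphere. Let $\cH_\eps(v)$ be its mean curvature vector in the sphere, projected orthogonally to the normal bundle of $M_\eps$. Write $\cH_\eps(v)=H_\eps+L_\eps v+Q_\eps(v)$. The geometry is bounded at the scale $\rho$, so $Q_\eps$ satisfies \eqref{E:Q}. We use the norms
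\[
\|v\|=\sup\rho^{-3/2}|v|_2,\qquad\|f\|'=\sup\rho^{1/2}|f|_0 .
\]

We claim that
\begin{equation}\label{E:Heps}
\|H_\eps\|'\le C\eps^2 .
\end{equation}
On a compact part of $\Sigma$ this is clear. On an end, for $\rho\le1/\eps$, the mean curvature depends smoothly on the metric and on the graph function. It vanishes if $g_\eps$ is replaced by the Euclidean metric, and also if $u_j$ is replaced by $0$. It is therefore $O(\eps^2\rho^2\cdot\rho^{-2}|u_j|_2)=O(\eps^2\rho^{-1/2})$. Where the cut-off acts it is $O(\rho^{-2}|u_j|_2)=O(\eps^{5/2})$, and beyond that it is zero. This proves \eqref{E:Heps}.

\emph{The linear equation.} On $\{\rho\ge\eps^{-1/2}\}$, the manifold $M_\eps$ consists of normal graphs of bounded height over the spheres $\eps^{-1}S_j$. At the scale $\rho$ these graphs have size $O(\eps^{1/2})$. For a small constant $r$, on $\{\rho\le8r/\eps\}$ the manifold $M_\eps$ is $O(r)$-close at the scale $\rho$ to a translate of $\Sigma$. In both cases we identify normal bundles by orthogonal projection. In particular we regard $\cW=\bigoplus\cW_j$ as a space of normal fields on $M_\eps$. We shall find a linear map $f\mapsto(Pf,\Psi f)$, with $\Psi f\in\cW$, such that
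\begin{equation}\label{E:Peps}
L_\eps Pf=f+\Psi f,\qquad\|Pf\|+\|\Psi f\|'\le C\|f\|'.
\end{equation}

Let $\|f\|'\le1$, and let $L_\Sigma$ be the Jacobi operator of $Y$. By Proposition \ref{P:euclid}(ii) we can solve $L_\Sigma v'=\chi(\eps\rho/r)f$ with $\|v'\|\le C$. Put $v_1=\chi(\eps\rho/4r)v'$ and $f_2=f-L_\Sigma v_1$. Then $f_2$ is supported in $\{\rho\ge r/\eps\}$ and
\[
\|v_1\|+\|f_2\|'\le C,\qquad\|L_\eps v_1-L_\Sigma v_1\|'\le Cr,
\]
with $C$ independent of $r$.

Apply Lemma \ref{L:sphere} to $f_2$ on each sphere $\eps^{-1}S_j$. Since $|f_2|_0\le C_r\eps^{1/2}$, we obtain $\psi\in\cW$ with $\|\psi\|'\le C_r$, together with a solution $v''$. Its $1$-jet vanishes at $\eps^{-1}x_0$, so $|v''|_2\le C_r\eps^{1/2}\rho^2$. Put $v_2=(1-\chi(\eps^{1/2}\rho))v''$. Then $\|v_2\|\le C_r$. The cut-off creates an error of size $C_r\eps^{1/2}$ where $\rho$ is comparable to $\eps^{-1/2}$. Including the difference between $L_\eps$ and the Jacobi operators of the spheres, we get
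\[
\|L_\eps v_2-f_2-\psi\|'\le C_r\eps^{1/4}.
\]
Thus $\|L_\eps(v_1+v_2)-f-\psi\|'\le Cr+C_r\eps^{1/4}$. This is at most $\frac12$ if we fix $r$ small and then take $\eps$ small. A Neumann series gives \eqref{E:Peps}.

\emph{The nonlinear equation.} Since $\rho\le2/\eps$, estimate \eqref{E:Q} gives
\[
\|Q_\eps(v)-Q_\eps(v')\|'\le C\eps^{-1/2}\big(\|v\|+\|v'\|\big)\|v-v'\|\qquad\text{if }\|v\|,\|v'\|\le c\eps^{1/2}.
\]
By \eqref{E:Heps}, the map $f\mapsto-H_\eps-Q_\eps(Pf)$ is a contraction of a ball $\{\|f\|'\le C\eps^2\}$. At its fixed point $\cH_\eps(Pf)=\Psi f\in\cW$.

Let $Y_\eps$ be the resulting immersion, scaled back to the unit sphere. It is minimal off the support of $\Psi f$, which gives (ii). After scaling, and away from $x_0$, both $Pf$ and $\Psi f$ are $O(\eps^{3/2})$. The space $\cW$ is finite-dimensional and consists of smooth fields, so elliptic regularity gives (i).
\end{proof}

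\section{Closed minimal submanifolds of almost round spheres}\label{S:proofs}

Recall that an immersed $n$-manifold with mean curvature vector $H$ for a metric $g$ is minimal for $e^{2\varphi}g$ if and only if
\begin{equation}\label{E:conformal}
H=n(\nabla\varphi)^\perp .
\end{equation}
We also use unique continuation \cite{aronszajn}: a Jacobi field on a connected manifold that vanishes on an open set vanishes everywhere.

\begin{proof}[Proof of Theorem \ref{T:A}]
\emph{Existence.} An immersion of $M$ in $\Sph^N$ misses a point, so $M$ immerses in $\R^N$ and Sections \ref{S:euclid} and \ref{S:close} apply. After a rotation we may assume that $x_0\in U$. The spheres $S_j$ are distinct and pass through $x_0$. So there are small disjoint closed balls $O_j\subset U\setminus\{x_0\}$ such that $O_j$ is centred on $S_j$ and misses all the other spheres. Let $D_j\subset S_j$ be a disc in the interior of $O_j$, and let $Y_\eps$ be given by Proposition \ref{P:close}.

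For small $\eps$, the immersion $Y_\eps$ meets $O_j$ in a single embedded sheet, which converges smoothly to $S_j\cap O_j$. The mean curvature $H$ of $Y_\eps$ is compactly supported in the interiors of these sheets and tends to $0$ in $C^\infty$. For $x$ in one of the sheets and $\xi$ a short normal vector at $x$, put
\[
\varphi(\exp_x\xi)=\tfrac1n\,\chi(|\xi|/r_0)\,\langle H(x),\xi\rangle .
\]
Here $r_0>0$ is small and independent of $\eps$. Extended by zero, $\varphi$ is supported in $\bigcup O_j$, satisfies \eqref{E:conformal}, and tends to $0$ in $C^\infty$ as $\eps\to0$. Fix $\eps$ so that $\varphi$ lies in the interior of the given neighbourhood, and write $g=e^{2\varphi}g_0$. The remaining changes to $\varphi$ will be arbitrarily small and supported in $O_1$. Let $\Omega\subset M$ be the preimage of the interior of $O_1$.

\emph{Nondegeneracy.} Let $L$ be the Jacobi operator for $g$, and let $\zeta\ge0$ be a nonzero bump function on $\Omega$. Choose $\phi$, supported in $O_1$, which vanishes to first order along the sheet and has normal Hessian $\zeta\,\mathrm{Id}$ there. The immersion is minimal for $e^{2t\phi}g$, with Jacobi operator $L-nt\zeta$. By unique continuation the form $\int\zeta|v|^2$ is positive definite on $\ker L$. So all the zero eigenvalues move to first order in $t$, and the kernel is trivial for small $t\ne0$. We replace $g$ by such a metric.

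\emph{Embeddedness.} Suppose that $N\ge2n+1$. By the implicit function theorem, for small $\phi$ supported in $O_1$ there is a nearby nondegenerate immersion $Y_\phi$ which is minimal for $e^{2\phi}g$. Its derivative with respect to $\phi$ at $0$ is $nL^{-1}(\nabla\phi)^\perp$. Here $(\nabla\phi)^\perp$ can be any smooth normal field compactly supported in $\Omega$.

We claim that these derivatives take arbitrary values at any two distinct points $x,x'\in M$. If not, there are normal vectors $a,a'$, not both zero, such that the solution $\gamma\in L^1$ of $L\gamma=a\delta_x+a'\delta_{x'}$ vanishes on $\Omega$. Since $M\setminus\{x,x'\}$ is connected, unique continuation gives $\gamma=0$. This is a contradiction.

The immersions $Y_\phi$ have no double points $(x,x')$ in a fixed open neighbourhood of the diagonal of $M\times M$. The complement of this neighbourhood is compact. By the claim, there is a finite-dimensional space of functions $\phi$ for which $(x,x',\phi)\mapsto(Y_\phi(x),Y_\phi(x'))$ is a submersion near this complement when $\phi$ is small. By Sard's theorem, for almost every small $\phi$ the map $Y_\phi\times Y_\phi$ is transverse there to the diagonal of $\Sph^N\times\Sph^N$. As $2n<N$, it misses that diagonal, and $Y_\phi$ is an embedding.
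\end{proof}

\begin{proof}[Proof of Theorem \ref{T:B}]
There are countably many diffeomorphism types $M_1,M_2,\dots$ of closed $n$-manifolds. Choose linear coordinates so that $\{x_1=x_2=0\}$ meets $U$, and consider the equators
\[
E_i=\{x\in\Sph^{2n+2}:x_1=i\,x_2\},\qquad i=1,2,\dots
\]
The closure of $\bigcup_{l\ne i}E_l$ meets $E_i$ only in $\{x_1=x_2=0\}$. So there is a closed ball $U_i\subset U$, centred on $E_i$, which misses every other $E_l$.

Apply Theorem \ref{T:A} to $M_i$ in $E_i\cong\Sph^{2n+1}$, with conformal factor supported in the concentric ball of half the radius. Extend this factor to a function $\varphi_i$ supported in $U_i$, by composing it with the nearest point projection to $E_i$ and multiplying by a fixed cut-off in the distance to $E_i$. The derivative of $\varphi_i$ normal to $E_i$ vanishes, and $E_i$ is totally geodesic. Hence the embedded copy of $M_i$ satisfies \eqref{E:conformal} for $\varphi_i$ in $\Sph^{2n+2}$.

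Each $\varphi_i$ may be taken as small as we like. We choose them so that $\varphi=\sum\varphi_i$ converges in $C^\infty$ to an element of the given neighbourhood. For $l\ne i$ the function $\varphi_l$ vanishes near $E_i$, so $\nabla\varphi=\nabla\varphi_i$ on $E_i$. Therefore every $M_i$ is minimal for $e^{2\varphi}g_0$. If $U$ is first replaced by a relatively compact open subset, then $\varphi$ is supported in $U$.
\end{proof}

\begin{remark}\label{R:round}
For a closed minimal submanifold of the round sphere, the flux of every Killing field through a separating hypersurface is zero. Each of our necks separates $M$ and carries nonzero flux, which is absorbed by the conformal change in the corresponding ball $O_j$. So the construction cannot yield $\varphi=0$. Whether every closed manifold is a minimal submanifold of some round sphere remains open.
\end{remark}

\end{document}
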